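\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kk}{\mathbf k}
\newcommand{\cb}{\mathcal B}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\cf}{\mathcal F}
\newcommand{\ch}{\mathcal H}
\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\co}{\mathcal O}
\newcommand{\cs}{\mathcal S}
\newcommand{\ct}{\mathcal T}
\newcommand{\cv}{\mathcal V}
\newcommand{\cz}{\mathcal Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bX}{\mathbb X}
\newcommand{\bW}{\bar W}
\newcommand{\tW}{\tilde W}
\newcommand{\tG}{\tilde G}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\git}{/\!/}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\a{\alpha}
\def\D{\Delta}
\def\L{\Lambda}
\def\l{\lambda}
\def\o{\omega}
\def\s{\sigma}
\def\i{^{-1}}

\theoremstyle{plain}
\newcommand{\stmtname}{}
\newtheorem*{stmtx}{\stmtname}
\newenvironment{stmt}[1]{\renewcommand{\stmtname}{#1}\begin{stmtx}}{\end{stmtx}}
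\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title[Vinberg degeneration of twisted commuting schemes]{Steinberg varieties and the Vinberg degeneration of twisted commuting schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We degenerate the commuting scheme of a disconnected group $G\rtimes\langle\s\rangle$, with $G$ simply connected, along the Vinberg semigroup. With no condition on the characteristic or on the order of $\s$, the family is Cohen--Macaulay, is flat over the Steinberg quotient and has normal fibers (Theorem 1.17). The proof rests on the Cohen--Macaulay property of the components of the twisted Steinberg variety (Theorem 1.12). For commuting pairs, this strengthens the equidimensionality theorem of \cite{He} and extends the theorem of \cite{SY} to disconnected groups and to bad primes.
\end{abstract}
\maketitle

No groups occur in the first two lemmas. Schemes are of finite type over an algebraically closed field $\kk$ of arbitrary characteristic. Fibers, fiber products and fixed loci carry their natural scheme structures.

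\begin{stmt}{Lemma 1.1} Let $f: M\to\bA^d$ be a morphism and $M_0=f\i(0)$. If $f$ is flat at the associated points of $M_0$, then it is flat at all points of $M_0$.
\end{stmt}

Let $\mathcal I$ be the ideal of $M_0$. By the local criterion, $f$ is flat at a point of $M_0$ if and only if the surjection $\co_{M_0}[t_1,\dots,t_d]\to\bigoplus_j\mathcal I^j/\mathcal I^{j+1}$ is injective there. Each graded piece of its kernel is a subsheaf of a free $\co_{M_0}$-module and vanishes at the associated points. So it is zero. \qed

\begin{stmt}{Lemma 1.2} Let $M\to S$ be a smooth morphism of smooth varieties, $\gamma$ an automorphism of $M$ over $S$, and $N\subset M$ a locally closed $\gamma$-stable subvariety which is smooth over $S$. Assume that $\dim M^\gamma=\dim S$. Near a point of $N^\gamma$, let $f$ be a function on $M^\gamma$ which annihilates the ideal of $N^\gamma$. Then $f|_{N^\gamma}$ is divisible by the determinant of $1-\gamma$ on the conormal bundle of $N$.
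\end{stmt}

Choose \'etale coordinates $u=(u_i)$, $v=(v_j)$ over $S$ such that $N$ is given by $v=0$. Write $\gamma^*v-v=Av$ for a square matrix $A$. In the local ring of $M$ modulo $\gamma^*u-u$, the ideals of $M^\gamma$ and $N^\gamma$ are generated by $Av$ and $v$. Both are regular sequences, by the assumption on the dimension. Hence $(Av):(v)=(Av,\det A)$ by \cite[2.3.10]{BH}. On $N^\gamma$, the matrix $A$ represents $\gamma^*-1$ on the conormal bundle. \qed

\subsection*{1.3} Let $G$ be a simply connected semisimple group over $\kk$, of dimension $n$. Fix a pinning, with maximal torus $T$, Borel subgroups $B=TU$ and $B^-$, Weyl group $W$, simple roots $\a_i$ and fundamental weights $\o_i$ $(i\in I)$. Let $\s$ be an automorphism preserving the pinning. Put $\tG=G\rtimes\langle\s\rangle$ and $D=G\s$.

Let $r$ be the number of $\s$-orbits on $I$. Since $\s$ permutes a basis of $X_*(T)$, both $T^\s$ and $H=T/(1-\s)T$ are tori of dimension $r$, and $T\to(1-\s)T$ is a $T^\s$-torsor. The weights $\o_O=\sum_{i\in O}\o_i$, for the orbits $O\subset I$, form a basis of $X^*(H)$. We write $e^\l$ for a character $\l$ regarded as a function. An orbit $O$ is a union of diagrams of type $A_1$ or of diagrams of type $A_2$. We call this the type of $O$.

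We recall some facts from \cite[\S 11]{St2}. The group $\bW=W^\s$ has representatives in $G^\s$. It is a Coxeter group, generated by the longest elements $s_O$ of the groups $W_O$, and its Bruhat order is induced from $W$. The sets $w(\Phi_O^+)$, $w\in\bW$, partition the roots of $G$. For such a set, let $a$ be the sum of its elements and $\mathfrak g_a$ the sum of its root spaces. These sums $a$ form a root system $\Sigma$ with Weyl group $\bW$. Its simple roots are $a_O=\o_O-s_O\o_O$, so its weight lattice is $X^*(H)$. We have
\[\tag{a} \det(1-t\s\mid\mathfrak g_a)=1-e^a(t)\qquad (t\in T).\]
It suffices to check this for $a=a_O$. Put $b=\sum_{i\in O}\a_i$. In type $A_1$ the determinant is $1-e^b$ and $a=b$. In type $A_2$ it is $(1-e^b)(1+e^b)$ and $a=2b$.

By \cite[VI, \S 3]{Bo}, $\kk[H]^{\bW}$ is a polynomial ring in the orbit sums $f_O$ of the $e^{\o_O}$. Over $\mathbb Z$, their logarithmic Jacobian is anti-invariant with highest term $\prod_O e^{\o_O}$, so it is the Weyl denominator. Thus

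(b) $H\to H/\bW\cong\bA^r$ is finite and flat, and its Jacobian is $\prod_{a>0}(1-e^a)$ up to a unit.

In particular $\bW$ acts freely on the open set $H^{\rs}$ where this product is nonzero. For a scheme over $H$ or $H/\bW$, the superscript $\rs$ denotes the corresponding open part.

\subsection*{1.4} Let $\cb$ be the flag variety and
$$Y=\{(g,B')\in D\times\cb;\ gB'g\i=B'\}=G\times_B B\s.$$
This is a smooth variety of dimension $n$. The projection $B\s\to H$ gives a $G$-invariant map $\nu: Y\to H$. The map $Y\to D$ is projective, and it is onto by \cite[7.2]{St1}. The normal bundle of $Y$ in $D\times\cb$ is the tangent bundle of $\cb$, so the canonical bundle of $Y$ is equivariantly trivial. The Jacobian of $Y\to D$ is $\det(1-g\mid T_{B'}\cb)$. By 1.3(a), this map is \'etale on $Y^{\rs}$.

The Steinberg variety of $D$ is $\cz=Y\times_D Y$. It has two maps $\nu_1,\nu_2$ to $H$. The relative position of its two Borel subgroups lies in $\bW$. The subscheme where it equals $w$ is $\cc_w=G\times_{B_w}B_w\s$, where $B_w=B\cap wBw\i$. Therefore

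(a) $\nu_1:\cc_w\to H$ is smooth with irreducible fibers of dimension $n-r$, and $\nu_2=w\i\nu_1$ on $\cc_w$.

So $\cz$ is a local complete intersection of dimension $n$ in $Y\times Y$. It is generically \'etale over $D$, hence reduced. Its irreducible components are the closures $\cz_w$ of the $\cc_w$. We write $\D$ for the diagonal $\cz_1$.

By (a), the $\cz_w^{\rs}=\cc_w^{\rs}$ are disjoint. Each is finite \'etale over $Y^{\rs}$, and the degree is $1$. Indeed, if $t\in T$ maps to $H^{\rs}$, then the finite set $\cb^{t\s}$ is fixed by $T^\s$. Since $T^\s$ contains the regular cocharacter $2\rho^\vee$, this set consists of the points $wBw\i$, $w\in\bW$.

Thus $Y^{\rs}$ is a $\bW$-torsor over an open set $D^{\rs}$. For $f\in\kk[H]^{\bW}$, the function $f\circ\nu$ descends to $D^{\rs}$. It is integral over $\kk[D]$, so it is regular on $D$. This gives the Steinberg morphism $\St: D\to H/\bW$. An element of $D^{\rs}$ normalizes two opposite Borel subgroups, so it is conjugate into $T\s$. It follows that $H/\bW=D\git G$.

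\begin{stmt}{Lemma 1.5} Let $w\in\bW$.

(1) Let $a\in\Sigma$ with $a>0$ and $w\i a>0$, and let $H'$ be an irreducible component of $\ker e^a$. Then $\cz_w\cap\nu_1\i(H')$ is irreducible and meets $\cc_w$.

(2) $\cz_w$ is regular in codimension one.
\end{stmt}

A component of $\cz_w\cap\nu_1\i(H')$ has dimension $n-1$, so it dominates $H'$ by 1.4(a). Its generic point lies in some $\cc_y$ with $y\le w$. Then $wy\i$ fixes $H'$ pointwise, so it is $1$ or $s_a$. As $s_aw>w$, we get $y=w$. Now (1) follows from 1.4(a).

Let $E\subset\cz_w$ be a prime divisor which misses the smooth open set $\cc_w$. Its generic point lies in some $\cc_y$ with $y<w$. The set $\nu_1(E)$ has dimension at least $r-1$ and is fixed by $wy\i$. So it is dense in a component $H'$ of some $\ker e^a$ with $a>0$, $w=s_ay$ and $y\i a>0$. By (1), $E=\cz_y\cap\nu_1\i(H')$. This maps onto the divisor $\nu\i(H')$ of $Y$. The proper birational map $\cz_w\to Y$ is an isomorphism over the generic point of that divisor. This proves (2). \qed

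\subsection*{1.6} By a kernel we mean an object of $D^b\mathrm{Coh}^G(Y\times Y)$ with support in $\cz$. Kernels are multiplied by convolution and act on $D^b\mathrm{Coh}^G(Y)$:
$$KK'=Rp_{13*}(p_{12}^*K\otimes^Lp_{23}^*K'),\qquad KF=Rp_{1*}(K\otimes^Lp_2^*F).$$
The unit is $\co_\D$. A kernel is called elementary if it is the cone of an endomorphism of $\co_\D$. We write $D^{\le0}$ for the complexes with no cohomology sheaves in positive degrees.

Set $K^\vee=R\mathcal Hom(K,\co_{Y\times Y})[n]$. The canonical bundles of $Y$ and $D$ are trivial, so Grothendieck duality gives $(KK')^\vee\cong K^\vee K'^\vee$, $\co_\D^\vee\cong\co_\D$ and $\co_\cz^\vee\cong\co_\cz$. Since $\cz$ has codimension $n$, the dual of a kernel in $D^{\le0}$ has no cohomology in negative degrees. Hence

(a) if $K$ and $K^\vee$ lie in $D^{\le0}$, then $K$ is a Cohen--Macaulay sheaf of pure dimension $n$.

For $\l\in X^*(T)$, let $\co(\l)$ be the pull-back to $Y$ of $G\times_B\kk_{-\l}$. The action of $g$ gives an equivariant isomorphism $\co(\l)\cong\co(\s\l)$. So $\co(\l)$ depends only on the class of $\l$ in $\bX=X^*(T)/(1-\s)=X^*(T^\s)$. Let $\theta_\l$ be the kernel given by $\co(\l)$ on $\D$. The bundle $\co(\rho)$ is ample, so Serre's theorem shows that

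(b) for $k\gg0$, $\ch^j(K\co(k\rho))=p_{1*}(\ch^j(K)\otimes p_2^*\co(k\rho))$, and this sheaf is zero only if $\ch^j(K)=0$.

Fix an orbit $O$, with standard parabolic subgroup $P_O$, and put $s=s_O$. Let $\o,\a\in\bX$ be the classes of $\o_i,\a_i$ for $i\in O$. Then $\o-s\o$ equals $\a$ in type $A_1$ and $2\a$ in type $A_2$. Let $\pi: Y\to Y_s=G\times_{P_O}P_O\s$ be the projection. As in 1.4, $Y_s$ is smooth with trivial canonical bundle, and $Y\times_{Y_s}Y=\D\cup\cz_s$ is a reduced local complete intersection of dimension $n$. Let $\Xi$ be its structure sheaf. Then $\Xi^\vee\cong\Xi$, and $\Xi$ acts as $L\pi^*R\pi_*$. Put
$$\ct_s=\co_{\cz_s},\qquad x=e^{\o_O}\circ\nu,\qquad x'=e^{s\o_O}\circ\nu.$$
On a power of $Y$, we write $x_j,x'_j$ for these functions on the $j$-th factor.

\begin{stmt}{Lemma 1.7} (1) $R\pi_*\co_Y$ is a free $\co_{Y_s}$-module with basis $1,x$.

(2) The natural map $\co_Y\to\ct_s\co_Y$ is an isomorphism. Moreover $\co_\cz\ct_s\cong\co_\cz$, and $\co_\cz\Xi=\co_\cz\oplus\co_\cz x_2$.

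(3) $\ct_s$ is invertible and $\ct_s\i\cong\ct_s^\vee$. There are exact sequences
$$0\to\ct_s\i\to\Xi\to\co_\D\to0,\qquad 0\to\co_\D\to\Xi\to\ct_s\to0,$$
and the cone of the composite $\ct_s\i\to\ct_s$ is elementary.

(4) If $s\l=\l$, then $\theta_\l\ct_s\cong\ct_s\theta_\l$. There is a morphism $\theta_{s\o}\ct_s\theta_{-\o}\to\ct_s\i$. It is an isomorphism in type $A_1$. In type $A_2$ its cone is $\theta_{-\a}C$ with $C$ elementary.
\end{stmt}

(1) A fiber of $\cb\to G/P_O$ is a product of $m$ flag varieties of $SL_2$ or $SL_3$, which $g$ permutes cyclically. Fix $i\in O$, and let $\cv$ be the direct image of $G\times_B\kk_{-\o_i}$ on $G/P_O$. It has rank $2$ or $3$. Then $Y$ is the fixed scheme of $g^m$ in the flag bundle of $\cv$ over $Y_s$. We show that it is the zero scheme of a section of a bundle $\cn$, of rank equal to the relative dimension. Such a section is regular, since $\dim Y=\dim Y_s$.

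In type $A_1$, a flag is a line $\ell$ and $\cn=\mathcal Hom(\ell,\cv/\ell)$. In type $A_2$, the action of $g^m$ is given by a nondegenerate bilinear form $\beta$ on $\cv$, with values in a line bundle on $Y_s$. A flag $\ell\subset\Pi$ is fixed if and only if $\beta(\ell,\Pi)=\beta(\Pi,\ell)=0$. So on a fiber $\cn^*=\ell\otimes\Pi+\Pi\otimes\ell$. This bundle is filtered by $\co(-2,0)$ and two copies of $\co(0,-1)$. Its exterior square is filtered by $\co(0,-2)$ and two copies of $\co(-2,-1)$. All these line bundles have no cohomology in any degree.

In both types the top exterior power of $\cn^*$ is the canonical bundle of the fiber. The Koszul complex therefore shows that $R\pi_*\co_Y$ is an extension of a line bundle by $\co_{Y_s}$. Take a local basis $1,\eta$ and write $x=c+d\eta$. The map $\pi$ is finite outside codimension two in $Y_s$. There its Jacobian is, up to a unit, the difference $\eta-\eta'$ of $\eta$ and its conjugate. By 1.3(a), the Jacobian is also $x-x'=d(\eta-\eta')$ up to a unit. So $d$ is a unit.

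(2) Let $\ct'\subset\Xi$ be the ideal of $\D$. It is Cohen--Macaulay, since $\Xi$ and $\co_\D$ are. Duality gives an exact sequence $0\to\co_\D\to\Xi\to\ct'^\vee\to0$. The quotient has no embedded points and has support $\cz_s$, so it is $\ct_s$.

By (1), $Rp_{1*}\Xi$ has basis $1,x_2$. The sections vanishing on $\cz_s$ are the multiples of $x_2-x_1'$, and those vanishing on $\D$ are the multiples of $x_2-x_1$. Hence we may take the map $\co_\D\to\Xi$ to be multiplication by $x_2-x'_1$. Also $Rp_{1*}\ct_s$ has basis $1$, and $Rp_{1*}\ct'$ has basis $x_2-x_1$. The same holds with the two factors interchanged.

Let $E$ be $\co_\cz$ or $\Xi$. Then $E$ is a derived pull-back from $Y\times Y_s$. For a sheaf $K$ on $Y\times_{Y_s}Y$, the projection formula gives
\[\tag{a} EK=E\otimes^Lp_2^*Rp_{2*}K.\]
This proves (2).

(3) By (a), $\Xi\ct'$ is a free $\Xi$-module with basis $x_2-x_3$. Multiplying $0\to\co_\D\to\Xi\to\ct_s\to0$ by $\ct'$, we get a triangle $\ct'\to\Xi\to\ct_s\ct'$. We compute its first map over $H^{\rs}$. It is multiplication by $(x_2-x_1')/(x_2-x_3)$ on the triples of Borel subgroups with $B_1=B_2\ne B_3$. There this quotient is $1$. So the map is the inclusion, and $\ct_s\ct'\cong\co_\D$. By symmetry $\ct'\ct_s\cong\co_\D$. Finally, $\ct'\to\ct_s$ is injective with cokernel $\co_\D/(x-x')$.

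(4) If $s\l=\l$, then $\co(\l)$ comes from $G/P_O$, which gives the first claim. The line of a flag in $\cv$ is $\co(s\o)$, and its last quotient is $\co(\o)$. On $Y\times_{Y_s}Y$, let $\delta$ be the map from the line of the first flag to the last quotient of the second. It vanishes on $\D$ and nowhere on $\cc_s$. So it gives an injection $\theta_{s\o}\ct_s\theta_{-\o}\to\ct'$, whose cokernel is the ideal of $\D$ in the scheme $\{\delta=0\}$. In type $A_1$ this scheme is $\D$.

In type $A_2$, choose a local basis $v_1,v_2,v_3$ adapted to the second flag $\ell\subset\Pi$. Then $\beta_{11}=\beta_{12}=\beta_{21}=0$, and $\beta_{13},\beta_{22},\beta_{31}$ are units. On $\{\delta=0\}$, the line of the first flag is isotropic and lies in $\Pi$. So it is spanned by $v=v_1+cv_2$ with $c^2=0$. The plane of the first flag must be the kernel of both forms
$$\beta(v,\cdot)=(0,c\beta_{22},\beta_{13}+c\beta_{23}),\qquad \beta(\cdot,v)=(0,c\beta_{22},\beta_{31}+c\beta_{32}).$$
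They are proportional if and only if $cf=0$, where $f=\beta_{13}/\beta_{31}-1$. Here $f$ is a $G$-invariant function on $Y$. It is nonzero, as the cokernel is supported on $\D\cap\cz_s$. Thus $\{\delta=0\}$ is locally $\operatorname{Spec}\co_Y[c]/(c^2,cf)$, where $c$ is a fiber coordinate on $\mathcal Hom(\ell,\Pi/\ell)=\co(\a)$. So the cokernel is $\co(-\a)/f\co(-\a)$ on $\D$. \qed

\begin{stmt}{Lemma 1.8} For a reduced expression $w=s_1\cdots s_k$ in $\bW$, the kernel $\ct_w=\ct_{s_1}\cdots\ct_{s_k}$ depends only on $w$, up to isomorphism.
\end{stmt}

We first prove the following statement, in the notation of 1.6.

(a) If $\l-s\l=j(\o-s\o)$ with $j\ge0$, then there is a morphism $\co(s\l)\to\ct_s\i\co(\l)$ whose cone is generated by the $\co(\l')$ with $\l'$ in the open segment between $\l$ and $s\l$.

The case $j=0$ follows from Lemma 1.7(2),(4). For $j\ge1$, Lemma 1.7(3),(4) gives morphisms
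$$\theta_{s\o}\ct_s\i\co(\l-\o)\to\theta_{s\o}\ct_s\co(\l-\o)\to\ct_s\i\co(\l).$$
The first cone is generated by $\co(\l-\o+s\o)$. The second is zero in type $A_1$ and is generated by $\co(\l-\a)$ in type $A_2$. If $j=1$, the middle term is $\co(s\l)$. If $j>1$, apply induction to the first term. This proves (a).

Fix a $\bW$-invariant Euclidean norm on $\bX\otimes\mathbb R$. Let $\cd_\mu$ be the thick subcategory generated by the $\co(\l)$ with $|\l|<|\mu|$. We claim that $\ct_s^{\pm1}$ preserves $\cd_\mu$, and use induction on $|\mu|$. Let $\l$ be as in (a), with $|\l|<|\mu|$. By (a), $\ct_s\i\co(\l)\in\cd_\mu$. Applying $\ct_s$ to (a) and using the claim for $\cd_\l$, we get $\ct_s\co(s\l)\in\cd_\mu$. By Lemma 1.7(3) we may exchange $\ct_s$ and $\ct_s\i$ in both statements. The claim follows.

Let $\mu$ be a positive multiple of $\rho$. We have
$$\operatorname{Ext}^\bullet(\co(\l),\co(\mu))=H^\bullet(U,\kk[B\s]\otimes\kk_{\l-\mu})^T.$$
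The weights of $T^\s$ on $\kk[B\s]$ and $\kk[U]$ are sums of negative roots. By the Hochschild complex, the right side vanishes unless $\l-\mu$ is a sum of classes of positive roots. In that case $|\l|\ge|\mu|$. So $\co(\mu)$ lies in the right orthogonal of $\cd_\mu$.

The object $\ct_{s_k}\i\cdots\ct_{s_1}\i\co(\mu)$ therefore lies in this orthogonal too. By (a), it is isomorphic to $\co(w\i\mu)$ in the quotient by $\cd_\mu$. The quotient functor is fully faithful on the orthogonal, so the object does not depend on the reduced expression.

Let $K$ be the kernel of one reduced expression times the inverse of the kernel of another. We have shown that $K\co(\mu)\cong\co(\mu)$. By 1.6(b) and \cite[III, 7.9.14]{EGA}, $K$ is a sheaf which is flat over the first factor, with Hilbert polynomial $1$. So it is a line bundle on the graph of a morphism $Y\to Y$. This morphism is the identity on $Y^{\rs}$, hence on $Y$. The line bundle is equivariantly trivial because $K\co(\mu)\cong\co(\mu)$. \qed

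\subsection*{1.9} The classes of the $\a_i$ are the simple roots of a root datum on $\bX$ with Weyl group $\bW$. It is a product of simply connected data and of one adjoint datum of type $B_m$ for each orbit of type $A_2$. Let $\tW=\bX\rtimes\bW$ be its extended affine Weyl group. We choose the length function such that
$$l(wt_\mu)=l(t_\mu)+l(w),\qquad l(t_\mu w)=l(t_\mu)-l(w)$$
for $w\in\bW$ and strictly dominant $\mu$.

The braid group of $\tW$ has generators $\ct_y$ $(y\in\tW)$, with $\ct_y\ct_{y'}=\ct_{yy'}$ when the lengths add. By \cite[(3.3.1)]{Ma} it has a second presentation. The generators are the $\ct_{s_O}$ and the lattice of the $\theta_\l$, where $\theta_\l=\ct_{t_\l}$ for dominant $\l$. The relations are the braid relations of $\bW$, together with
$$\ct_s\theta_\l=\theta_\l\ct_s\ \text{ if } s\l=\l,\qquad \ct_s\theta_{s\l}\ct_s=\theta_\l\ \text{ if } s\l=\l-\a.$$
By Lemmas 1.7 and 1.8 our kernels satisfy these relations. So an invertible kernel $\ct_y$ is defined, up to isomorphism, for each $y\in\tW$. Moreover,

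(a) for every simple reflection $s$ of $\tW$, there is a morphism $\ct_s\i\to\ct_s$ with elementary cone.

This property is preserved by conjugation, and it holds in $\bW$ by Lemma 1.7(3). In a simply connected factor, the affine node is either joined to a finite node by a simple edge or moved to one by an element of length zero. So $\ct_{s_0}$ is conjugate to a finite generator. In an adjoint factor of type $B_m$, it is conjugate to $K=\theta_\a\ct_s\i$ by $\ct_{s_1}\cdots\ct_{s_{m-1}}$, where $s=s_m$ belongs to the orbit of type $A_2$. Since $s$ fixes $\o-\a$, Lemma 1.7(4) gives a morphism $K\i\to K$ with elementary cone.

\begin{stmt}{Proposition 1.10} For all $v,w\in\bW$, we have $\ct_v\i\ct_w\in D^{\le0}$. The kernel $\ct_w$ is a Cohen--Macaulay sheaf of pure dimension $n$.
\end{stmt}

For $u=t_\l v\in\tW$, put $\theta_u=\theta_\l\ct_{v\i}\i$. If $\mu$ is sufficiently dominant, then $\theta_\mu\theta_u=\ct_{t_\mu u}$. It follows that $\theta_u\ct_y=\theta_{uy}$ if $l(y)=0$. It also follows that for a simple reflection $s$ of $\tW$, the kernel $\theta_{us}$ is $\theta_u\ct_s$ or $\theta_u\ct_s\i$. We prove by induction on $l(y)$ that
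\[\tag{a} \theta_u\ct_y\co_Y\in D^{\le0}\quad\text{for all } u,y\in\tW.\]

If $l(y)=0$, this object is a line bundle, by Lemma 1.7(2). Otherwise write $\ct_y=\ct_s\ct_{y'}$ with $l(y')<l(y)$. If $\theta_u\ct_s=\theta_{us}$, we are done by induction. If not, 1.9(a) gives a triangle
$$\theta_{us}\ct_{y'}\co_Y\to\theta_u\ct_y\co_Y\to F,$$
where $F$ is the cone of an endomorphism of $\theta_u\ct_{y'}\co_Y$. The outer terms lie in $D^{\le0}$, and (a) follows.

Take $u=v\i$ and $y=wt_{k\rho}$. Then (a) says that $\ct_v\i\ct_w\co(k\rho)\in D^{\le0}$, and the first assertion follows from 1.6(b). Since $\ct_w^\vee\cong\ct_{w\i}\i$, the second follows from 1.6(a). \qed

\subsection*{1.11} For $w\in\bW$, put
$$d_w=\prod_{a>0,\ w\i a>0}(1-e^a)\in\kk[H].$$
We regard $d_w$ as a function on $\cz$ through $\nu_1$. There are functions $\xi_w\in\kk[H\times H]$ such that

(a) $\xi_w(h,v\i h)=0$ unless $v\le w$, and $\xi_w(h,w\i h)$ is $d_w(h)$ up to a unit.

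Indeed, write
$$f_O(h)-f_O(h')=\sum_{O'}A_{O,O'}(h,h')\bigl(e^{\o_{O'}}(h)-e^{\o_{O'}}(h')\bigr).$$
By 1.3(b), we can take $\xi_1=\det A$. If $w=ys_O>y$, take $\xi_w=(\xi_y-s_O\xi_y)/(e^{\o_O}-e^{s_O\o_O})$, with the operations applied in the second variable. These functions are versions of the Schubert classes of \cite{KK}. We pull them back to $\cz$ by $(\nu_1,\nu_2)$.

\begin{stmt}{Theorem 1.12} (1) For $w\in\bW$, the variety $\cz_w$ is normal and Cohen--Macaulay, it is flat over $H$, and $\ct_w\cong\co_{\cz_w}$.

(2) Let $w_1,\dots,w_N$ be an enumeration of $\bW$ refining the Bruhat order. Let $(\xi_w)$ be any family satisfying 1.11(a), and put $\cf_j=(\xi_{w_1},\dots,\xi_{w_j})\subset\co_\cz$. Then $\cf_N=\co_\cz$ and $\cf_j/\cf_{j-1}\cong\co_{\cz_{w_j}}$.
\end{stmt}

Over $H^{\rs}$ we have $\ct_w=\co_{\cz_w}$. So Proposition 1.10 allows us to regard $\ct_w$ as a sheaf of rational functions on $\cz_w$. By Lemma 1.7(2) it contains $1$, and $1$ generates $p_{1*}\ct_w$.

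For a subset $\Omega\subset\bW$ which is closed downwards, let $\cf_\Omega\subset\co_\cz$ be the ideal of $\bigcup_{v\notin\Omega}\cz_v$. We show by induction on $l(w)$ that

(a) if $w$ is maximal in $\Omega$, then the image of $\cf_\Omega$ in $\co_{\cz_w}$ is $d_w\ct_w$.

The other components through a point of $\cc_w$ are among the $\cz_v$ with $v>w$. So near this point $\cf_\Omega$ annihilates the ideal of $\cc_w$. Apply Lemma 1.2 to the action of $g$ on $Y\times\cb\to Y$ and to the locus of relative position $w$. By 1.3(a), the image of $\cf_\Omega$ is divisible by $d_w$ on $\cc_w$. The sheaf $\ct_w/d_w\ct_w$ is Cohen--Macaulay, and its associated points lie in $\cc_w$ by Lemma 1.5(1). Hence the image is contained in $d_w\ct_w$.

For the other inclusion we may take $\Omega=\{v\le w\}$. If $w=1$, use $\xi_1$. Otherwise let $w=ys>y$ with $s=s_O$, and put $\cf=\cf_{\{v\le y\}}$. By induction, $\cf\to d_y\ct_y$ is onto and its kernel is filtered by sheaves $\ct_v$. Each $\ct_v\Xi$ is a sheaf, being an extension of $\ct_v$ and $\ct_{vs}$ by Lemma 1.7(3). Therefore the composite
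$$\phi:\cf\Xi\to d_y\ct_y\Xi\to d_y\ct_y\ct_s=d_y\ct_w$$
is a surjection of sheaves.

Taking the coefficient of $x_2$ in Lemma 1.7(2) gives a second map $\psi:\cf\Xi\to\co_\cz\Xi\to\co_\cz$. Over $H^{\rs}$, a section of $\cf\Xi$ is a function $f(g,B_1,B_2,B_3)$, and $\psi(f)$ is the sum of $f/(x_2-x_2')$ over the two choices of $B_2$. So $\psi$ takes values in $\cf_{\{v\le w\}}$. On $\cz_w$, only the $B_2$ in position $y$ from $B_1$ contributes, and for it $x_2-x_2'$ is $d_y/d_w$ up to a unit. Thus $\psi|_{\cz_w}$ is $(d_w/d_y)\phi$ up to a unit, and its image is $d_w\ct_w$. This proves (a).

By (a), $\co_\cz$ has a filtration with quotients $\ct_v$, starting with $\ct_1=\co_\D$. Dualizing, we get an exact sequence $0\to K\to\co_\cz\to\co_\D\to0$ in which $K$ is filtered by sheaves $\ct_v\i$. By Proposition 1.10, $K\ct_w\in D^{\le0}$. Hence $\co_\cz\cong\co_\cz\ct_w\to\ct_w$ is onto. So $\ct_w$ is generated by its global sections. These are multiples of $1$, and thus $\ct_w=\co_{\cz_w}$.

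Therefore $\cz_w$ is Cohen--Macaulay. It is normal by Lemma 1.5(2), and it is flat over $H$ by 1.4(a). Finally, (a) and 1.11(a) show by induction that $\cf_j=\cf_{\{w_1,\dots,w_j\}}$. This gives (2). \qed

\begin{rmk} For the Grothendieck resolution of a Lie algebra, the braid group action is due to Bezrukavnikov and Riche \cite{BR}. They prove the Cohen--Macaulay property and the description of $\ct_w$ in characteristic zero or greater than the Coxeter number. The plan of bounding a kernel together with its inverse is theirs. The orthogonality argument in Lemma 1.8 comes from the theory of exotic sheaves \cite{Be}. The induction in Proposition 1.10 is a categorical form of the alcove walks of \cite{Ra}.
\end{rmk}

\begin{stmt}{Corollary 1.13} Let $w_0$ be the longest element of $W$. The scheme
$$\cz^{(2)}=\{(\zeta,\zeta')\in\cz\times\cz;\ \nu_1(\zeta)=w_0\nu_1(\zeta'),\ \nu_2(\zeta)=w_0\nu_2(\zeta')\}$$
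is Cohen--Macaulay of pure dimension $2n-r$, and it is flat over $H$.
\end{stmt}

Put $w^*=w_0ww_0$. The functions $\xi_w\circ(w_0,w_0)$, indexed by $w^*$, again satisfy 1.11(a). So Theorem 1.12(2) applies to both factors with the same functions on $\cz^{(2)}$. Filter the structure sheaf by the ideals $(\xi_{w_1},\dots,\xi_{w_j})$. The $j$-th quotient is cyclic. It is killed by the ideal of $\cz_{w_j}$ in the first factor and by the ideal of $\cz_{w_j^*}$ in the second. Hence it is a quotient of the structure sheaf of $\cz_{w_j}\times_H\cz_{w_j^*}$.

By Theorem 1.12(1), this fiber product is Cohen--Macaulay of pure dimension $2n-r$ and flat over $H$. Over $H^{\rs}$, the scheme $\cz^{(2)}$ is the disjoint union of these fiber products and the $d_w$ are units. So the quotient map is injective over $H^{\rs}$. By flatness it is injective everywhere, and the corollary follows. \qed

\subsection*{1.14} Let $X$ be the wonderful compactification of the adjoint group of $G$, and let $\mathbf V$ be the nondegenerate locus of the Vinberg semigroup. For $J\subset I$, let $P_J,P_J^-$ be the standard opposite parabolic subgroups, with Levi subgroup $L_J$. Let $1_J\in\bA^I$ be the indicator function of $J$. We use the following facts, which hold in any characteristic. See \cite{Vi}, \cite{Rt}, \cite[\S 4]{Wa} and \cite[\S 6.1]{BK}.

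(a) The group $(G\times G\times T)\rtimes\langle\s\rangle$ acts on $\mathbf V$, and $\mathbf V$ is a principal $T$-bundle over the projective variety $X$.

(b) There is a smooth equivariant morphism $\mathbf V\to\bA^I$. On the target, $G\times G$ acts trivially, $T$ acts through the simple roots and $\s$ permutes the coordinates. The fiber over $1_J$ is
$$V_J=(G\times G)/(P_J^-\times_{L_J}P_J).$$
If $\s(J)=J$, then $\s$ fixes its base point. In particular $V_I=G$.

(c) The $G\times G$-orbits of $X$ are the images $X_J=V_J/Z(L_J)$. The closure of $X_J$ is the union of the $X_{J'}$ with $J'\subset J$. The fibers of $X_J\to G/P_J^-\times G/P_J$ are isomorphic to the affine variety $L_J/Z(L_J)$.

Put $\bA=(\bA^I)^\s\cong\bA^r$, and let $V\subset\mathbf V$ be its inverse image. The $T^\s$-orbits of $\bA$ are those of the points $1_J$ with $\s(J)=J$. A pair $\gamma=(h_1\s,h_2\s)\in D^2$ acts by $z\mapsto(h_1,h_2)\s(z)$. It preserves the fibers of $V\to\bA$, and $\gamma(tz)=\s(t)\gamma(z)$ for $t\in T$. Set
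\begin{gather*}
\L=\{(g,z)\in D\times V;\ (g,g)z=z\},\\
\cs=\{(\gamma,z)\in D^2\times V;\ \gamma z=z\},\qquad \cm=\cs\times_{D^2}\cs.
\end{gather*}
Our object is $\L$. We pass through $\cm$ because it carries an action of the larger group $\mathbf G=G\times G\times T^\s\times T^\s$. Let $\cm_0$ be the fiber of $\cm\to\bA\times\bA$ over the origin.

\begin{stmt}{Lemma 1.15} (1) Let $\gamma\in D^2(\kk[[\tau]])$ and $z\in V(\kk((\tau)))$ with $\gamma z=z$. Then $\l(\tau)z\in V(\kk[[\tau]])$ for some cocharacter $\l$ of $T^\s$.

(2) The closure of every $\mathbf G$-orbit in $\cm$ meets $\cm_0$.
\end{stmt}

By 1.14(a), there is a unique cocharacter $\l$ of $T$ with $\l(\tau)z\in\mathbf V(\kk[[\tau]])$. Applying $\gamma$, we see that $\s\l$ has the same property. So $\s\l=\l$, which proves (1).

Let $((g_1,g_2),z,z')\in\cm$. After conjugation we may assume that $g_1\in B\s$. Act by $(2\rho^\vee(\tau),1)$ and let $\tau\to0$. The pair $(g_1,g_2)$ has a limit. By (1), so do $z$ and $z'$ after correction by $T^\s\times T^\s$. The images of these limits in $X$ are fixed by $(2\rho^\vee,1)$. The stabilizer in $G\times1$ of a point of $X_J$ is conjugate to the product of $Z(L_J)$ and the unipotent radical of $P_J^-$. It contains a regular cocharacter only if $J=\emptyset$. So the limit lies in $\cm_0$. \qed

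\begin{stmt}{Proposition 1.16} The scheme $\cm$ is Cohen--Macaulay of pure dimension $2n+3r$. The morphism $\cm\to\bA\times\bA\times D\git G$ is flat, and $\cm^{\rs}\to\bA\times\bA$ is smooth.
\end{stmt}

By 1.14(b), the action map $D^2\times V\to V\times_\bA V$ is smooth. So $\cs$ is smooth over $V$ and over $\bA$. Over the open $T^\s$-orbit of $\bA$, the two entries of $\gamma$ are conjugate. Hence $\cs\to D^2$ factors through $Q=D\times_{D\git G}D$. This defines the map to $D\git G$, and $\cm=\cs\times_Q\cs$.

The variety $V_\emptyset$ is a $T$-torsor over $\cb\times\cb$. A pair $\gamma\in B^-\s\times B\s$ with torus parts $t_1,t_2$ acts on its fiber over $(B^-,B)$ by $t\mapsto t_1\s(t)t_2\i$. So the fiber $\cs_0$ of $\cs$ over $0\in\bA$ is a $T^\s$-torsor over
\[\tag{a} \{(y,y')\in Y\times Y;\ \nu(y)=w_0\nu(y')\}.\]
Consequently $\cm_0$ is a $T^\s\times T^\s$-torsor over $\cz^{(2)}$. By Corollary 1.13, it is Cohen--Macaulay of pure dimension $2n+r$ and flat over $D\git G$. In particular its associated points lie in $\cm_0^{\rs}$.

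By 1.4, the scheme (a) is \'etale over the smooth variety $Q^{\rs}$. The fiberwise criterion shows that $\cs\to Q\times\bA$ is smooth along $\cs_0^{\rs}$. So $\cm\to\bA\times\bA$ is smooth along $\cm_0^{\rs}$. By Lemma 1.1, it is flat along all of $\cm_0$. It follows that along $\cm_0$ the scheme $\cm$ is Cohen--Macaulay of dimension $2n+3r$ and flat over $\bA\times\bA\times D\git G$.

The locus where these properties hold is open and $\mathbf G$-stable. By Lemma 1.15(2) it is all of $\cm$. An orbit closure lies in a single fiber over $D\git G$, so the same argument proves the smoothness on $\cm^{\rs}$. \qed

\begin{stmt}{Theorem 1.17} Let $G$ be simply connected and semisimple over an algebraically closed field of any characteristic, and let $D=G\s$ be as in 1.3.

(1) The scheme $\L$ is Cohen--Macaulay of pure dimension $\dim G+2r$, and $\L\to\bA\times D\git G$ is flat.

(2) For every $J\subset I$ with $\s(J)=J$, the fiber
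$$\L_J=\{(g,z)\in D\times V_J;\ (g,g)z=z\}$$
is normal and Cohen--Macaulay of pure dimension $\dim G+r$. The morphism $\L_J\to D\git G$ is flat, and its fibers are Cohen--Macaulay of pure dimension $\dim G$.

(3) The twisted commuting scheme $\L_I=\{(g,h)\in D\times G;\ gh=hg\}$ is integral.
\end{stmt}

On the part of $\cm$ where $z'\in V_I=G$, we have $g_1=z'g_2z'^{-1}$. So this part is isomorphic to $G\times\L$ by
$$((g_1,g_2),z,z')\mapsto\bigl(z',(g_2,(z'^{-1},1)z)\bigr).$$
Proposition 1.16 now gives (1), and all of (2) except normality. It also shows that $\L^{\rs}\to\bA$ is smooth.

By 1.16(a), $\L_\emptyset$ is a $T^\s$-torsor over the subscheme $\{\nu_1=w_0\nu_2\}$ of $\cz$. This subscheme is flat over $D\git G$ and agrees with $\cz_{w_0}$ over $H^{\rs}$. So it equals $\cz_{w_0}$, and $\L_\emptyset$ is normal by Theorem 1.12.

Let $N\subset\L$ be the set of points at which the fiber of $\L\to\bA$ is not geometrically normal. It is $T^\s$-stable, and it is closed by \cite[IV, 12.1.6]{EGA}. Suppose that it is nonempty. Choose $J$ minimal such that $N_J=N\cap\L_J$ is nonempty. Then $J\ne\emptyset$. Consider the projection
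$$q:N_J\to D\times G/P_J^-\times G/P_J.$$
A point of the image consists of an element $g\notin D^{\rs}$ and two parabolic subgroups normalized by $g$. By \cite[7.2]{St1} it lifts to $\cz-\cz^{\rs}$. So the image has dimension at most $n-1$.

We claim that a fiber of $q$ has finite image in $X_J$. This image lies in an affine variety, by 1.14(c). If it were infinite, the fiber would have a $\kk((\tau))$-point whose limit in $X$ lies in some $X_{J'}$ with $J'\subsetneq J$. By Lemma 1.15(1), $N$ would then meet $\L_{J'}$. This contradicts the choice of $J$.

If $(g,z)$ and $(g,tz)$ both lie in $\L_J$, with $t\in T$, then $t$ lies in the stabilizer of $1_J$ in $T^\s$. This stabilizer has dimension at most $r-1$. So the fibers of $q$ have dimension at most $r-1$, and $N_J$ has codimension at least two in $\L_J$. As $\L_J$ is Cohen--Macaulay, Serre's criterion shows that $N_J$ is empty. This contradiction proves (2).

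By flatness, $\L_I^{\rs}$ is dense in $\L_I$. Let $t\s\in T\s\cap D^{\rs}$ and let $h\in G$ commute with $t\s$. Then $h$ permutes $\cb^{t\s}$ and preserves $\nu$, which separates the points of this set. So $h$ normalizes $B$ and $B^-$, and hence $h\in T^\s$. Thus $\L_I^{\rs}$ is the image of the irreducible variety $G\times(T\s\cap D^{\rs})\times T^\s$. This proves (3). \qed

\begin{rmk} (1) For connected groups in characteristic zero, irreducibility is due to Richardson \cite{Ri}. Ginzburg \cite{Gi} proved that the normalization of the commuting variety of a complex reductive Lie algebra is Cohen--Macaulay. Sempliner and Yang \cite{SY} proved that the commuting schemes of a connected reductive group and of its Lie algebra are normal and Cohen--Macaulay in pretty good characteristic; see also \cite{Ch} in characteristic zero. None of these results is used above.

For $\L_I$, the cases added here are those with $\s\ne1$, in particular when the characteristic divides the order of $\s$, and those of bad characteristic. As far as we know, the statements about the family $\L$ and its intermediate fibers are new even for $\s=1$ over $\mathbb C$. We prove nothing about Lie algebras in bad characteristic.

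(2) The idea of studying commuting matrices through a degeneration to triangular conditions is Knutson's \cite{Kn}. For $\s=1$, the scheme $\cs$ is a multi-parameter form of the interpolating group scheme of \cite{DG}.

(3) The scheme $\L_I$ is the variety $\L_{I,D}$ of \cite{He}, where its fibers over $D\git G$ are shown to be equidimensional. For $J\ne I$, the definition of $\L_J$ uses a pair of opposite parabolic subgroups, as in the group compactification of \cite{HL}. It differs from the variety $\L_{J,D}$ of \cite{He}, which uses a pair of conjugate ones.
\end{rmk}

\begin{stmt}{Corollary 1.18} (1) For any two connected components $D_1,D_2$ of $\tG$, the scheme of commuting pairs in $D_1\times D_2$ is integral, normal and Cohen--Macaulay.

(2) The same scheme, formed from the Chevalley group over $\mathbb Z$, is flat over $\mathbb Z$.

(3) Restriction to $T\s\times T^\s$ gives an isomorphism $\kk[\L_I]^G\cong\kk[H\times T^\s]^{\bW}$.
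\end{stmt}

The substitutions $(g,h)\mapsto(h,g)$ and $(g,h)\mapsto(g,g^{\pm1}h)$ reduce (1) and (2) to the case $D_1=G\s^j$, $D_2=G$. So (1) is Theorem 1.17 for $\s^j$.

Let $C$ be the scheme in (2), localized at a prime $p$, and let $C'$ be the closure of its generic fiber. Then $C'$ contains the section $(\s^j,1)$. So its special fiber is nonempty and has the dimension of the generic fiber. By Theorem 1.17, the special fiber of $C$ is integral of that dimension. Hence the two special fibers agree. As $C'$ is flat, its ideal $\mathcal I$ satisfies $\mathcal I=p\mathcal I$. But $\mathcal I$ is killed by a power of $p$. So $\mathcal I=0$, and (2) follows.

Restriction gives a morphism $(H\times T^\s)/\bW\to\L_I\git G$, whose target is normal. The pairs which normalize a common Borel subgroup form a closed set containing $\L_I^{\rs}$, so every pair does. Conjugating by $2\rho^\vee(\tau)$ and letting $\tau\to0$, we see that the morphism is onto. The $\bW$-torsor $\L_I\times_DY^{\rs}$ over $\L_I^{\rs}$ maps to $H\times T^\s$ by taking torus parts. This map is $G$-invariant and $\bW$-equivariant, so it gives an inverse over $H^{\rs}$. Finally, a surjective birational morphism from an affine variety to a normal affine variety is an isomorphism, since a function on the source can have no polar divisor on the target. This proves (3). \qed

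\begin{rmk} The argument of \cite{He} starts from the finiteness of the number of conjugacy classes in a Steinberg fiber, due to Lusztig \cite{Lu} and, for disconnected groups, to Spaltenstein \cite{Sp}. We have not used this result, and it follows from Theorem 1.17(2). Indeed, the elements of a Steinberg fiber with centralizer of dimension $d$ form a set of dimension at most $n-d$. This is the dimension of each conjugacy class in that set.
\end{rmk}

\end{document}
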